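\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}

\title{Quenched diffusive limit with optimal rates for\\
self-repelling Brownian polymers in $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
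The \emph{self-repelling Brownian polymer} (SRBP) of Durrett and Rogers is a diffusion driven away from its own smoothed occupation measure. Horv\'ath, T\'oth and Vet\H o proved that in $d\ge3$, when the initial profile is a smoothed massless free field, its finite dimensional distributions are asymptotically Brownian, in probability with respect to the profile.

Under the same assumptions we prove the invariance principle for \emph{almost every} initial profile, and a \emph{local limit theorem} in total variation. We also find the \emph{optimal rate of convergence} of the quenched characteristic function. It is $t^{-1/4}$ in $d=3$, $(t^{-1}\log t)^{1/2}$ in $d=4$, and $t^{-1/2}$ in $d\ge5$.

The main tool is a Nash-type decay estimate for the joint semigroup of the particle and the profile, valid for any strength of the interaction.
\end{abstract}

\section{Introduction and background}

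The SRBP, which goes back to \cite{NRW,DR}, is the solution of
\begin{equation}\label{srbp}
\mathrm dX_t=\mathrm dB_t-\Big(\grad\omega(X_t)+\int_0^t\grad V(X_t-X_s)\dd s\Big)\dd t .
\end{equation}
Here $B$ is a standard Brownian motion in $\R^d$, $V$ is a smooth positive definite bump function, and $\omega$ is the \emph{initial profile}. The model is the continuum relative of the `true' self-avoiding walk of Amit, Parisi and Peliti \cite{APP}. For both models the predicted behaviour is as follows:
\begin{itemize}
\item[--] in $d=1$, displacement of order $t^{2/3}$ and a non-Gaussian limit;
\item[--] in $d=2$, a logarithmic correction to the diffusive scale;
\item[--] in $d\ge3$, diffusive scaling and a Brownian limit.
\end{itemize}
Superdiffusive bounds for the SRBP were proved in \cite{TTV} for $d=1$ and in \cite{TV} for $d=2$. An invariance principle in $d=2$, under weak coupling scaling, is due to Cannizzaro and Giles \cite{CG}.

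For $d\ge3$ the strongest result known to us is that of Horv\'ath, T\'oth and Vet\H o \cite{HTV09,HTV12}. They found a Gaussian law $\pi$ for $\omega$ which makes the profile seen from the particle stationary and ergodic. Using Kipnis\,--\,Varadhan theory \cite{KV} and the graded sector condition \cite{SVY}, they proved a CLT for the finite dimensional distributions, in $\pi$-probability and without a rate. The question of a CLT for $\pi$-almost all profiles is raised in the introduction of \cite{HTV09}.

We answer this question, with convergence in path space (Theorem \ref{thm:ip}). We determine the exact order of the error in the CLT and in the martingale approximation (Theorem \ref{thm:rate}). Finally, we prove heat kernel bounds and a local limit theorem (Theorem \ref{thm:local}).

The outline of the argument comes from quantitative homogenization: a Poincar\'e inequality in the environment turns heat kernel decay into variance bounds. This is the method of Gloria, Neukamm and Otto \cite{GNO}. See also \cite{Mou}, and \cite{GT}, where the same dimension dependence appears for balanced environments. Deducing a quenched invariance principle from a subdiffusive bound on the quenched mean is an idea of \cite{DL,RS}, building on \cite{MW}.

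What is missing for the SRBP is the heat kernel bound. Nash's argument \cite{Nash} uses conservation of mass in each fixed environment, and here the particle changes its environment. Our main observation is that the mass, regarded as an element of $L^2(\pi)$, changes no faster than a weighted Dirichlet norm of the solution. Inserting this into Nash's inequality improves any given decay exponent when $d>2$, and four rounds give the sharp one.

Section \ref{s:setup} contains the precise statements. Section \ref{s:op} sets up the Fock space and the a priori estimates. The decay estimate is proved in Section \ref{s:decay}, and the theorems in Section \ref{s:proof}.

\section{Formal setup and results}\label{s:setup}

\subsection{The stationary measure}

Throughout, $d\ge3$, and $V$ is a real, spherically symmetric Schwartz function with
\[
\wh V(p):=\int e^{-ip\cdot x}V(x)\dd x\ge0,\qquad \wh V(0)>0 .
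\]
Let $\Omega$ be the space of smooth functions on $\R^d$ which, with all their derivatives, grow more slowly than any positive power. Put $\tau_x\omega=\omega(x+\cdot)$. Let $\pi$ be the centred Gaussian measure on $\Omega$ with covariance $(-\Delta)^{-1}V$, that is,
\[
\int\omega(x)\omega(y)\dd\pi=\int e^{ip\cdot(x-y)}\nu(\mathrm dp),\qquad
\nu(\mathrm dp):=(2\pi)^{-d}|p|^{-2}\wh V(p)\dd p .
\]
Write $\bP_{x,\omega}$ for the law of the solution of \eqref{srbp} with $X_0=x$. Set $\bP_\omega=\bP_{0,\omega}$ and $\bP=\int\bP_\omega\,\pi(\mathrm d\omega)$. The profile at time $t$, in the fixed and in the moving frame, is
\[
\zeta_t:=\omega+\int_0^tV(\cdot-X_s)\dd s,\qquad \eta_t:=\tau_{X_t}\zeta_t .
\]
Both $(X_t,\zeta_t)$ and $\eta_t$ are Markov processes. We use the following result as an input.

\begin{theorem*}[{\cite[Theorem 1]{HTV09}, \cite{HTV12}}]
The measure $\pi$ is stationary and ergodic for the process $\eta_t$.
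\end{theorem*}

\subsection{Results}

\begin{theorem}\label{thm:ip}
There is $\sigma^2\in(1,\infty)$ such that the following holds for $\pi$-almost every $\omega$. Under $\bP_\omega$, the processes $t\mapsto X_{Nt}/(\sigma\sqrt N)$ converge in law in $C([0,\infty),\R^d)$, as $N\to\infty$, to standard Brownian motion. Moreover $t^{-1}\bE_\omega|X_t|^2\to d\sigma^2$.
\end{theorem}

For $t\ge1$ let
\[
\Lambda(t):=\begin{cases}t^{1/2},&d=3,\\ 1+\log t,&d=4,\\ 1,&d\ge5.\end{cases}
\]

\begin{theorem}\label{thm:rate}
There is $C=C(d,V)$ such that (i)--(iii) hold for all $t\ge1$.

\noindent(i) The quenched characteristic function satisfies
\begin{equation}\label{char}
\sup_{q\in\R^d}\int\Big|\bE_\omega e^{iq\cdot X_t}-e^{-\sigma^2|q|^2t/2}\Big|^2\pi(\mathrm d\omega)\le C\,\frac{\Lambda(t)}t .
\end{equation}
(ii) There is a continuous martingale $M$ with stationary increments, $M_0=0$ and covariance $\sigma^2tI$, for which
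\begin{equation}\label{mart}
\int|\bE_\omega X_t|^2\,\pi(\mathrm d\omega)\le\bE|X_t-M_t|^2\le C\Lambda(t).
\end{equation}
(iii) $\big|\bE|X_t|^2-d\sigma^2t\big|\le C\Lambda(t)$.

\noindent(iv) The rates in (i) and (ii) are optimal in every $d\ge3$. As $t\to\infty$, the left-hand side of \eqref{char} is not $o(\Lambda(t)/t)$, and the leftmost term of \eqref{mart} is not $o(\Lambda(t))$.
\end{theorem}

By Girsanov's theorem, $X_t$ has a density $p_t^\omega$ under $\bP_\omega$. Let $\bar p_t$ be the centred Gaussian density with covariance $\sigma^2tI$.

\begin{theorem}\label{thm:local}
(i) There is $C=C(d,V)$ such that, for $t\ge1$,
\[
\sup_y\bP(|X_t-y|\le1)\le Ct^{-d/2},\qquad
\iint\bP_\omega(|X_t-y|\le1)^2\dd y\,\pi(\mathrm d\omega)\le Ct^{-d/2}.
\]
(ii) There is a probability density $m$ on $(\Omega,\pi)$ such that
\[
\lim_{t\to\infty}\iint\big|p_t^\omega(y)-\bar p_t(y)\,m(\tau_y\omega)\big|\dd y\,\pi(\mathrm d\omega)=0 .
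\]
\end{theorem}

\noindent{\bf Remarks.}
(1) The constant $\sigma^2$ is that of \cite{HTV09}, where $\sigma^2\ge1$ is shown. The strict inequality was anticipated in \cite{CG}.

(2) By Theorem \ref{thm:local}(ii), the law of $\tau_{X_t}\omega$ under $\bP$ tends to $m\,\mathrm d\pi$ in total variation. By \eqref{yaglom} below, this is also the law of $-\zeta_t$. If $V\ge0$, then $\zeta_t(0)$ increases with $t$, so $m$ is not constant.

(3) As in \cite{HTV09}, the initial profile is sampled from $\pi$. We do not prove the conjectured CLT for the empty profile $\omega\equiv0$, which to our knowledge remains open. For a related model, the weakly once-reinforced walk in high dimensions, such a result was recently obtained by different methods in \cite{EK}.

\medskip
Below, $\lesssim$ denotes an inequality up to a constant depending on $d$, $V$ and the index $r$ of the norm in use. These constants never depend on $q$, $t$ or the resolvent parameter.

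\section{Spaces and operators}\label{s:op}

\subsection{Spaces}

Let $\cH$ be the complex space $L^2(\Omega,\pi)$, with scalar product antilinear in the first argument, and write $\la f\ra=\int f\dd\pi$. Squared norms of vector valued functions are summed over the components.

We use the Wiener chaos decomposition \cite{Jan}. It identifies $f\in\cH$ with a sequence of symmetric kernels $f_j\in L^2(\nu^{\otimes j})$, $j\ge0$, so that $\|f\|^2=\sum_j\|f_j\|^2$ and $\omega(x)$ has kernel $e^{ip\cdot x}$. The number operator is $(\cN f)_j=jf_j$, and $\Pi_n$ is the projection onto the degrees $j\le n$. Put
\[
\|f\|_{(r)}:=\|(1+\cN)^{r/2}f\|,\qquad Jf(\omega):=f(-\omega).
\]
Thus $J=(-1)^{\cN}$.

\subsection{Operators}

The generator $\nabla$ of the translations multiplies $f_j$ by $i(p_1+\dots+p_j)$. For $q\in\R^d$ let $\nabla_q:=\nabla+iq$. Let $\cC$ be the space of vectors of finite degree in the domain of $\nabla^2$.

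The Malliavin derivative is defined, for $\nu$-almost every $k$, by
\[
(D_kf)_{j-1}(p_1,\dots,p_{j-1}):=\sqrt j\,f_j(p_1,\dots,p_{j-1},k).
\]
It satisfies
\begin{equation}\label{poincare}
\int|\la D_kf\ra|^2\nu(\mathrm dk)\le\Var f\le\la f,\cN f\ra=\int\|D_kf\|^2\nu(\mathrm dk).
\end{equation}
We need the two annihilation operators
\[
af:=\int(-ik)\,D_kf\,\nu(\mathrm dk),\qquad \cD f:=\int|k|^2D_kf\,\nu(\mathrm dk).
\]
The first is vector valued, and multiplication by $\grad\omega(0)$ equals $a+a^*$. The second is differentiation in the direction $V$. The norms of $af$, $a^*f$ and $\cD f$ are $\lesssim\|f\|_{(1)}$. Directly from the kernels,
\begin{equation}\label{comm}
\begin{gathered}
D_k\nabla_q=\nabla_{q+k}D_k,\qquad D_ka=aD_k,\qquad D_ka^*=a^*D_k+ik,\\
a\cdot\nabla_q-\nabla_q\cdot a=\cD .
\end{gathered}
\end{equation}

The estimate behind the graded sector condition in \cite{HTV09} takes the form
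\begin{equation}\label{sector}
\|af\|\le\kappa\|\cN^{1/2}\nabla_qf\|,\qquad
\kappa^2:=\sup_{K\in\R^d}\int\frac{|k|^2}{|K+k|^2}\,\nu(\mathrm dk)<\infty .
\end{equation}
To prove it, apply Schwarz's inequality to the integral defining $(af)_{j-1}$, with weight $|K+k|$ and $K=q+p_1+\dots+p_{j-1}$.

For a unit vector $e$ we write $\varphi(\omega):=-e\cdot\grad\omega(0)$, so that
\[
e\cdot X_t=e\cdot B_t+\int_0^t\varphi(\eta_s)\dd s\qquad\text{under }\bP.
\]

\subsection{The infinitesimal generator, Yaglom reversibility}

By stationarity,
\[
P_t^qf(\omega):=\bE_\omega\big[e^{iq\cdot X_t}f(\eta_t)\big]
\]
is a contraction semigroup on $\cH$. Let $R_z^q=\int_0^\infty e^{-zt}P_t^q\dd t$ for $\re z>0$.

If $f$ is a polynomial in finitely many values of the field, It\^o's formula gives
\begin{equation}\label{ito}
\mathrm d\big(e^{iq\cdot X_t}f(\eta_t)\big)=e^{iq\cdot X_t}\big(G_qf(\eta_t)\dd t+\nabla_qf(\eta_t)\cdot\mathrm dB_t\big),
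\end{equation}
where, by \eqref{comm},
\begin{equation}\label{gen}
G_q:=\tfrac12\nabla_q^2-(a+a^*)\cdot\nabla_q+\cD=\tfrac12\nabla_q^2-a^*\cdot\nabla_q-\nabla_q\cdot a .
\end{equation}
The polynomials of degree at most $n$ form a translation invariant dense subspace of $\Pi_n\cH$, and hence a core for $\nabla^2$ there. So \eqref{ito} extends to $\cC$, and the generator of $P^q_t$ extends $G_q|_{\cC}$. We denote this generator by $G_q$ as well.

The truncations and weights in the next proof are the usual ones in the theory of the graded sector condition \cite{SVY,KLO}.

\begin{proposition}\label{prop:apriori}
Let $q\in\R^d$, $r\ge0$ and $\re z>0$.

\noindent(a) The space $\cC$ is a core for $G_q$. On the domain of $G_q$, formula \eqref{ito} holds and $\re\la f,G_qf\ra=-\frac12\|\nabla_qf\|^2$. Also $(P_t^q)^*=JP_t^qJ$.

\noindent(b) There are constants $C_r$, with $C_0=1$, such that
\begin{equation}\label{energy}
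\|P_t^qf\|_{(r)}^2+\int_0^t\|\nabla_qP_s^qf\|_{(r)}^2\dd s\le C_r\|f\|_{(r)}^2 .
\end{equation}
(c) Let $f\in\cC$ and $u=R_z^qf$. There are $u^n\in\cC$ such that $(u^n,\nabla_qu^n,G_qu^n)$ tends to $(u,\nabla_qu,G_qu)$ in every norm $\|\cdot\|_{(r)}$. For $\nu$-almost every $k$,
\begin{equation}\label{deriv}
D_ku=R_z^{q+k}\big(D_kf-ik\cdot\nabla_qu\big).
\end{equation}
(d) $\|\nabla R_\lambda^0\varphi\|_{(r)}\lesssim1$ for all $\lambda>0$.
\end{proposition}

\begin{proof}
Put $w_j=(j+b)^r$, with $b\ge1$ so large that
\[
\kappa\sqrt{j+1}\,(w_{j+1}-w_j)\le\tfrac14\sqrt{w_jw_{j+1}}\qquad\text{for all }j\ge0.
\]
The scalar product $\la f,g\ra_w=\sum_j w_j\la f_j,g_j\ra$ defines a norm equivalent to $\|\cdot\|_{(r)}$. For $f\in\cC$, \eqref{gen} and \eqref{sector} give
\begin{equation}\label{diss}
\re\la f,G_qf\ra_w=-\tfrac12\|\nabla_qf\|_w^2-\sum_j(w_{j+1}-w_j)\re\la af_{j+1},\nabla_qf_j\ra\le-\tfrac14\|\nabla_qf\|_w^2 .
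\end{equation}
For $r=0$ the sum vanishes.

On $\Pi_n\cH$, the operator $G^n:=\Pi_nG_q\Pi_n$ is a skew-symmetric perturbation of $\frac12\nabla_q^2$ with relative bound zero. It therefore generates a contraction semigroup, with domain $\Pi_n\cC$. It satisfies \eqref{diss}, and $(G^n)^*=JG^nJ$.

For $f\in\cC$ and $n$ large, let $u^n=(z-G^n)^{-1}f$. Then
\begin{equation}\label{galerkin}
\re z\,\|u^n\|_w^2+\tfrac14\|\nabla_qu^n\|_w^2\le|\la f,u^n\ra_w| .
\end{equation}
So $u^n$ and $\nabla_qu^n$ are bounded, uniformly in $n$, in every norm $\|\cdot\|_{(r)}$. The error $(z-G_q)u^n-f=a^*\cdot\nabla_q(u^n)_n$ satisfies
\[
\|(z-G_q)u^n-f\|_{(r)}\lesssim n^{-1/2}\|\nabla_qu^n\|_{(r+2)}\to0 .
\]
Hence $(z-G_q)\cC$ is dense, and $\cC$ is a core. The identities in (a) extend from $\cC$ by closure.

By the Trotter\,--\,Kato theorem, $e^{tG^n}\Pi_n\to P_t^q$ strongly. This gives the formula for the adjoint. It also gives (b), by \eqref{diss} and lower semicontinuity.

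We have $u^n\to u$ in the graph norm of $G_q$, and hence $\nabla_qu^n\to\nabla_qu$. Interpolation with the uniform bounds gives the convergence in (c). By \eqref{comm},
\[
D_k(z-G_q)u^n=(z-G_{q+k})D_ku^n+ik\cdot\nabla_qu^n .
\]
Apply $R_z^{q+k}$ and pass to the limit in $L^2(\nu;\cH)$ to obtain \eqref{deriv}.

Finally, for $q=0$ and $f=\varphi$, the right-hand side of \eqref{galerkin} is $w_1|\la e\cdot au^n\ra|\le w_1\kappa\|\nabla u^n\|$. This proves (d).
\end{proof}

The formula for the adjoint, for all $q$, is the Yaglom reversibility of \cite{HTV09}. Under $\bP$,
\begin{equation}\label{yaglom}
(\eta_0,X_t,\eta_t)\quad\text{has the same law as}\quad(-\eta_t,-X_t,-\eta_0).
\end{equation}

\section{Decay of the semigroup}\label{s:decay}

\subsection{The process in the fixed frame}

Let $\cK=L^2(\R^d\times\Omega,\mathrm dx\otimes\pi)$ and
\[
T_tv(x,\omega):=\bE_{x,\omega}\,v(X_t,\zeta_t).
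\]
The operators $\cN$ and $J$ act on the variable $\omega$, and $\grad$ acts on $x$. Define the fibres of $v$ by
\[
v^q(\omega)=\int e^{-iq\cdot x}v(x,\tau_{-x}\omega)\dd x .
\]
Then $\|v\|^2=(2\pi)^{-d}\int\|v^q\|^2\dd q$, and
\[
(T_tv)^q=P_t^qv^q,\qquad(\grad v)^q=\nabla_qv^q,\qquad(\cN v)^q=\cN v^q .
\]
Thus Proposition \ref{prop:apriori} gives
\begin{equation}\label{energyK}
\|T_tv\|_{(r)}^2+\int_0^t\|\grad T_sv\|_{(r)}^2\dd s\le C_r\|v\|_{(r)}^2 .
\end{equation}
It also gives $T_t^*=JT_tJ$, and $\re\la v,Lv\ra=-\frac12\|\grad v\|^2$ for the generator $L$ of $T_t$.

Since $T_t$ preserves positivity, the duality extends to all non-negative measurable functions. In particular $\mathrm dx\otimes\pi$ is invariant, and $T_t$ is a contraction on $L^1(\mathrm dx\otimes\pi)$.

\subsection{Variation of the mass}

For $v\ge0$ we write
\[
v_t:=T_tv,\qquad m_t(\omega):=\int v_t(x,\omega)\dd x .
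\]
For a diffusion in a static divergence-free drift, $m_t$ would not depend on $t$. Part (a) of the next lemma is our substitute for this. Part (b) is needed only for the local limit theorem.

\begin{lemma}\label{lem:mass}
(a) If $v\ge0$ is integrable and $\|v\|_{(1)}<\infty$, then for $s<t$,
\[
\|m_t-m_s\|\lesssim\int_s^t\|\grad v_u\|_{(1)}\dd u .
\]
(b) For real $F\in\cH$,
\[
\iint\bE_{x,\omega}|F(\zeta_t)-F(\omega)|^2\dd x\,\pi(\mathrm d\omega)\lesssim t\,\|F\|_{(1)}^2 .
\]
\end{lemma}

\begin{proof}
Let $F(\omega)=\Phi(\omega(y_1),\dots,\omega(y_n))$, with $\Phi$ real and bounded together with all its derivatives. Let $h_F(x,\omega)$ be the derivative of $F$ in the direction $V(\cdot-x)$. This function is bounded and belongs to $\cK$. Since $\zeta$ is differentiable in time,
\begin{equation}\label{chain}
F(\zeta_t)-F(\zeta_0)=\int_0^th_F(X_s,\zeta_s)\dd s .
\end{equation}
Moreover, $h_F$ is a divergence in $x$:
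\[
h_F=\int|k|^2e^{-ik\cdot x}D_kF\,\nu(\mathrm dk)=\operatorname{div}g_F,\qquad
g_F:=\int ik\,e^{-ik\cdot x}D_kF\,\nu(\mathrm dk).
\]
By Plancherel's formula,
\[
\|g_F\|^2=\int\wh V(k)\|D_kF\|^2\nu(\mathrm dk)\lesssim\la F,\cN F\ra .
\]
The map $F\mapsto g_F$ lowers the degree by one. Therefore, for any $f\in\cK$,
\begin{equation}\label{hF}
|\la h_F,f\ra|\lesssim\sum_{j\ge1}\sqrt j\,\|F_j\|\,\|\grad f_{j-1}\|
\le\min\big\{\|F\|\,\|\grad f\|_{(1)},\ \|F\|_{(1)}\|\grad f\|\big\}.
\end{equation}

(a) Regard $F$ as a bounded function of $(x,\omega)$. By \eqref{chain} and the relation $h_{JF}=-Jh_F$,
\[
JT_tJF=F-\int_0^tJT_uJh_F\dd u .
\]
Integrate this against $v$ and use duality. We get
\[
\la F(m_t-m_s)\ra=-\int_s^t\la h_F,v_u\ra\dd u .
\]
Now apply the first bound in \eqref{hF} and take the supremum over $F$ with $\|F\|\le1$.

(b) Put $H_s=\int_0^sT_uh_F\dd u$. By \eqref{chain} and invariance, the quantity to be bounded is $I=2\int_0^t\la h_F,H_s\ra\dd s$. Since $\partial_sH_s=LH_s+h_F$ and $H_0=0$, we have $\int_0^t\|\grad H_s\|^2\dd s\le I$. The second bound in \eqref{hF} now gives $I\lesssim\|F\|_{(1)}\sqrt{tI}$, as required. Cylinder functions are dense for $\|\cdot\|_{(1)}$, so Fatou's lemma gives the general case.
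\end{proof}

\subsection{The Nash iteration}

\begin{proposition}\label{prop:nash}
Let $v\ge0$ and $A:=\|v\|_{(8)}+\|m_0\|<\infty$. Then $m_t$ converges in $\cH$ as $t\to\infty$, and
\begin{equation}\label{decay}
\|m_t\|\lesssim A,\qquad\|v_t\|\lesssim A(1+t)^{-d/4},\qquad\|v_t\|_{(1)}\lesssim A(1+t)^{-7d/32}.
\end{equation}
Moreover, for $0<\lambda\le1$,
\begin{equation}\label{green}
\Big\|\int_0^\infty e^{-\lambda t}v_t\dd t\Big\|^2\lesssim A^2\Lambda(1/\lambda).
\end{equation}
\end{proposition}

\begin{proof}
We may take $A=1$. Suppose that $\|v_t\|^2\lesssim(1+t)^{-\gamma}$ for some $\gamma\ge0$ with $\gamma\ne8/7$. By \eqref{energyK}, this is true for $\gamma=0$.

H\"older's inequality and \eqref{energyK} give
\[
\|v_t\|_{(1)}\le\|v_t\|^{7/8}\|v_t\|_{(8)}^{1/8}\lesssim(1+t)^{-7\gamma/16}.
\]
Applying \eqref{energyK} from time $t\ge1$ on, we get
\[
\int_t^{2t}\|\grad v_s\|_{(1)}\dd s\lesssim t^{1/2}\|v_t\|_{(1)}\lesssim t^{(1-7\gamma/8)/2}.
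\]
Sum this over dyadic intervals. Lemma \ref{lem:mass}(a) yields
\[
\|m_t\|^2\lesssim(1+t)^\beta,\qquad\beta:=\max\{1-7\gamma/8,\,0\},
\]
and it shows that $m_t$ converges if $\gamma>8/7$.

Since $v_s\ge0$, the Fourier transform of $v_s(\cdot,\omega)$ is bounded by $m_s(\omega)$. Split the frequencies at modulus $\rho$ and integrate over $\omega$:
\[
\|v_s\|^2\le\rho^{-2}\|\grad v_s\|^2+C\rho^d\|m_s\|^2 .
\]
Average over $s\in[t,2t]$, take $\rho^2=2^d/t$, and use \eqref{energyK} with $r=0$. For $t\ge1$ we find
\[
\|v_{2t}\|^2\le2^{-d}\|v_t\|^2+Ct^{\beta-d/2}.
\]
Hence $\|v_t\|^2\lesssim(1+t)^{\beta-d/2}$.

We may thus replace $\gamma$ by $\frac d2-\beta$, which is at least $\frac32-\beta$. Starting from $\gamma=0$, we obtain in turn the exponents $\frac12$, $\frac{15}{16}$ and $\frac{169}{128}$. The last one exceeds $\frac87$. The next round therefore has $\beta=0$ and gives $\gamma=d/2$. This proves \eqref{decay} and the convergence of $m_t$.

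For $d\ne4$, \eqref{green} follows from \eqref{decay} and the triangle inequality. Let $d=4$. Splitting the frequencies at $\rho=(1+s)^{-1/2}$ gives
\[
\|(-\Delta_x)^{-1/2}v_s\|^2\lesssim\rho^2\|m_s\|^2+\rho^{-2}\|v_s\|^2\lesssim(1+s)^{-1}.
\]
So $\la v_s,v_t\ra\lesssim(1+s)^{-1/2}\|\grad v_t\|$, and the left-hand side of \eqref{green} is at most
\[
2\int_0^\infty e^{-\lambda t}\int_0^t\la v_s,v_t\ra\dd s\dd t\lesssim\int_0^\infty e^{-\lambda t}(1+t)^{1/2}\|\grad v_t\|\dd t .
\]
By \eqref{energyK} and \eqref{decay}, an interval $[T,2T]$ with $T\ge1$ contributes $\lesssim e^{-\lambda T}$. The sum over dyadic $T$ is $\lesssim1+\log(1/\lambda)$.
\end{proof}

\subsection{Variance of resolvents}

\begin{proposition}\label{prop:var}
Let $q\in\R^d$ and $\re z=\lambda\in(0,1]$. Then
\begin{equation}\label{var}
\Var(R_z^q1)\lesssim\Lambda(1/\lambda)\,\|\nabla_qR_z^q1\|_{(8)}^2,\qquad
\|R_\lambda^0\varphi\|_{(1)}^2\lesssim\Lambda(1/\lambda).
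\end{equation}
\end{proposition}

\begin{proof}
We first show that, for every $g\in\cH$,
\begin{equation}\label{fibre}
\int\|R_z^{q+k}g\|^2\,\wh V(k)\dd k\lesssim\Lambda(1/\lambda)\|g\|_{(8)}^2 .
\end{equation}
By Mehler's formula, $(1+\cN)^{-1}$ preserves positivity. Hence
\[
g^+:=(1+\cN)^{-4}\big|(1+\cN)^4g\big|
\]
satisfies $|g|\le g^+$ and $\|g^+\|_{(8)}=\|g\|_{(8)}$.

Let $W$ be the Bessel kernel with $\wh W(k)=(1+|k|^2)^{-d/2}$. It is positive, it lies in $L^1\cap L^2$, and $\wh V\lesssim\wh W^2$. The function $f(x,\omega)=e^{iq\cdot x}W(x)g(\tau_x\omega)$ has fibres $f^{q+k}=\wh W(k)g$. So the left-hand side of \eqref{fibre} is $\lesssim\|\int_0^\infty e^{-zt}T_tf\dd t\|^2$.

Now $|f|\le v:=W(x)g^+(\tau_x\omega)$, and so $|T_tf|\le T_tv$. For this $v$ we have $A\lesssim\|g\|_{(8)}$. Thus \eqref{green} proves \eqref{fibre}.

Since $D_k1=0$ and $D_k\varphi=-ik\cdot e$, formula \eqref{deriv} reads, for $h=R_z^q1$ and $u=R_\lambda^0\varphi$,
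\begin{equation}\label{two}
D_kh=-iR_z^{q+k}\big(k\cdot\nabla_qh\big),\qquad D_ku=-iR_\lambda^k\big(k\cdot(e+\nabla u)\big).
\end{equation}
Insert these into \eqref{poincare}, and apply \eqref{fibre} to each component of $\nabla_qh$ and of $e+\nabla u$. For $u$, use also $\la u\ra=0$ and Proposition \ref{prop:apriori}(d).
\end{proof}

\section{Proofs of the theorems}\label{s:proof}

Write $u_\lambda:=R_\lambda^0\varphi$. This function is real, has mean zero, and depends linearly on $e$.

\subsection{Martingale approximation}

We prove parts (ii) and (iii) of Theorem \ref{thm:rate}. For $\lambda/2\le\lambda'\le\lambda\le1$, Proposition \ref{prop:apriori}(a) and \eqref{var} give
\[
\tfrac12\|\nabla(u_\lambda-u_{\lambda'})\|^2=\la u_\lambda-u_{\lambda'},\lambda'u_{\lambda'}-\lambda u_\lambda\ra\lesssim\lambda\Lambda(1/\lambda).
\]
Summing over dyadic scales, we see that $\nabla u_\lambda$ has a limit $\xi_e$ as $\lambda\to0$, and
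\begin{equation}\label{xi}
\|\nabla u_\lambda-\xi_e\|^2\lesssim\lambda\Lambda(1/\lambda).
\end{equation}
Define $M$ and $\sigma$ by
\[
e\cdot M_t:=\int_0^t\big(e+\xi_e(\eta_s)\big)\cdot\mathrm dB_s,\qquad\sigma^2:=1+\|\xi_e\|^2 .
\]
Since $\la\xi_e\ra=0$ and the model is rotation invariant, $M_t$ has covariance $\sigma^2tI$. By \eqref{ito},
\[
e\cdot(X_t-M_t)=u_\lambda(\eta_0)-u_\lambda(\eta_t)+\lambda\int_0^tu_\lambda(\eta_s)\dd s+\int_0^t(\nabla u_\lambda-\xi_e)(\eta_s)\cdot\mathrm dB_s .
\]
Take $\lambda=1/t$. Then \eqref{var} and \eqref{xi} give the second inequality in \eqref{mart}. The first one holds because $\bE_\omega M_t=0$.

Next, let $S(t)=\bE(e\cdot X_t)^2$ and $\mu_t(\omega)=\bE_\omega(e\cdot X_t)$. By the Markov property and \eqref{yaglom},
\[
S(2t)-2S(t)=2\,\bE\big[(e\cdot X_t)\,\mu_t(\eta_t)\big]=-2\la\mu_t,J\mu_t\ra=O(\Lambda(t)).
\]
We know that $S(t)/t\to\sigma^2$. Therefore
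\[
|S(t)/t-\sigma^2|\lesssim\sum_{j\ge0}\frac{\Lambda(2^jt)}{2^jt}\lesssim\frac{\Lambda(t)}t,
\]
which is (iii).

Finally, $\|\varphi\|^2=\la\varphi,(\lambda-G_0)u_\lambda\ra$. Only the components of $u_\lambda$ of degree at most two contribute, so by \eqref{gen} and \eqref{sector} this is $\lesssim\|\nabla u_\lambda\|$ for $\lambda\le1$. Hence $\xi_e\ne0$ and $\sigma^2>1$. Since $\frac12\|\nabla u_\lambda\|^2\le\la\varphi,u_\lambda\ra$, we also obtain
\begin{equation}\label{ulow}
\|u_\lambda\|\gtrsim1\qquad(0<\lambda\le1).
\end{equation}

\subsection{The quenched invariance principle}

We prove Theorem \ref{thm:ip}. For $j\ge1$ put $n=2^{4j}$, $b=2^j$ and
\[
Z_j:=\max_{i\le n/b}|X_{ib}-M_{ib}|+\max_{i\le n/b}\ \sup_{0\le s\le b}|X_{ib+s}-X_{ib}| .
\]
The process $X-M$ has stationary increments under $\bP$. Each $X_{ib}-M_{ib}$ is a sum of its increments over dyadic intervals, with at most one interval of each length $2^l$, $j\le l\le4j$. Since $\Lambda(t)\lesssim t^{1/2}$, the first maximum has $L^2(\bP)$-norm
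\[
\lesssim\sum_{l\ge j}\big(n2^{-l}\,2^{l/2}\big)^{1/2}\lesssim\sqrt n\,2^{-j/4}.
\]
The drift is Gaussian at each fixed time, so each supremum in the second term has $L^8(\bP)$-norm $\lesssim b$. Their maximum has norm $\lesssim(n/b)^{1/8}b\le\sqrt n\,2^{-j/4}$.

Thus $\sum_j2^{-4j}\bE Z_j^2<\infty$. For $\pi$-almost every $\omega$ it follows that
\begin{equation}\label{Z}
2^{-2j}Z_j\to0\qquad\bP_\omega\text{-almost surely and in }L^2(\bP_\omega).
\end{equation}

By the ergodic theorem, for almost every $\omega$ the bracket of $M$, divided by $t$, tends $\bP_\omega$-almost surely to $\sigma^2I$. The martingale invariance principle \cite[Theorem 7.1.4]{EKu} therefore applies to $M$ under $\bP_\omega$.

Fix $T>0$, and for large $N$ choose $j$ with $2^{4(j-1)}<NT\le2^{4j}$. Then
\[
\sup_{t\le T}\big|X_{Nt}-M_{b\lfloor Nt/b\rfloor}\big|\le Z_j,\qquad b/N\to0 .
\]
So \eqref{Z} transfers the invariance principle from $M$ to $X$.

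Lastly, $\bE_\omega|M_t|^2=\int_0^tP_s^0H(\omega)\dd s$, where $H=\sum_{l=1}^d|e_l+\xi_{e_l}|^2\in L^1(\pi)$. The pointwise ergodic theorem for Markov semigroups gives $t^{-1}\bE_\omega|M_t|^2\to d\sigma^2$ almost everywhere. By \eqref{Z}, the same holds for $X$. \qed

\subsection{Rate of convergence}

We prove Theorem \ref{thm:rate}(i). Fix $t\ge1$ and $q=\theta e$ with $\theta>0$. Write $\lambda=1/t$, $\Lambda=\Lambda(t)$ and
\[
\psi_s=P_s^q1,\qquad c_s=\la\psi_s\ra,\qquad b_s=\|\psi_s-c_s\|,\qquad\epsilon_s=\psi_s-e^{-\sigma^2\theta^2s/2}.
\]
The semigroup property gives
\[
\epsilon_t=P_s^q\epsilon_{t-s}+e^{-\sigma^2\theta^2(t-s)/2}\epsilon_s,
\]
so $\|\epsilon_t\|\le\|\epsilon_{t-s}\|+\|\epsilon_s\|$. Averaging over $s$, we see that it suffices to prove
\begin{equation}\label{goal}
\int_0^t\|\epsilon_s\|^2\dd s\lesssim\Lambda .
\end{equation}

\paragraph{Fluctuations.} The Laplace transform of $\psi$ is $R_z^q1$. Integrate the first bound in \eqref{var} along the line $\re z=\lambda$. Plancherel's formula and \eqref{energy} give
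\begin{equation}\label{b}
\int_0^tb_s^2\dd s\lesssim\Lambda\int_0^\infty\|\nabla_q\psi_s\|_{(8)}^2\dd s\lesssim\Lambda .
\end{equation}
It remains to compare $c_s$ with $e^{-\sigma^2\theta^2s/2}$ in $L^2[0,t]$.

\paragraph{The mean, for $\theta^2\Lambda\ge1$.} We have $\theta|c_s|\le\|\nabla_q\psi_s\|$. So both functions have squared norm $\lesssim\theta^{-2}\le\Lambda$.

\paragraph{The mean, for $\theta^2\Lambda<1$.} Let $u=u_\lambda$ and $f=1+i\theta u$. On $\cC$,
\[
G_q=G_0+i\theta e\cdot\nabla+i\theta\varphi-\tfrac12\theta^2 .
\]
By Proposition \ref{prop:apriori}(c), $f$ is in the domain of $G_q$, and
\[
G_qf=-\tfrac12\theta^2f+i\theta\lambda u-\theta^2(e\cdot\nabla u+\varphi u).
\]
Substitute $-\varphi u=e\cdot a^*u+e\cdot au$ and $\la e\cdot au\ra=-\la\varphi,u\ra$. This gives
\[
G_qf=-\tfrac12\sigma^2\theta^2f+i\theta\lambda u+\theta^2\big(\delta+g+e\cdot a^*u\big),
\]
where
\[
\delta=\tfrac12(\sigma^2-1)-\la\varphi,u\ra,\qquad
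g=-e\cdot\nabla u+e\cdot au-\la e\cdot au\ra+\tfrac i2(\sigma^2-1)\theta u .
\]
Since $\la\varphi,u\ra=\lambda\|u\|^2+\frac12\|\nabla u\|^2$, \eqref{var} and \eqref{xi} give $|\delta|\lesssim\sqrt{\Lambda/t}$. Also $\la g\ra=0$. Finally $\|g\|\lesssim1$, by \eqref{sector}, Proposition \ref{prop:apriori}(d) and $\theta\|u\|\lesssim1$.

Put $y_s:=\la P_s^qf,1\ra=\la Jf,\psi_s\ra$. Then
\[
y_0=1,\qquad |y_s-c_s|\lesssim b_s,\qquad y_s'=\la JG_qf,\psi_s\ra .
\]
The pairing of a mean zero function with $\psi_s$ is bounded by its norm times $b_s$. The creation term satisfies
\[
|\la J(e\cdot a^*u),\psi_s\ra|\le\|u\|\,\|a\psi_s\|\lesssim\sqrt\Lambda\,\|\nabla_q\psi_s\|_{(1)} .
\]
Consequently,
\[
\big|y_s'+\tfrac12\sigma^2\theta^2y_s\big|\lesssim\frac{\theta\sqrt\Lambda}t\,b_s+\theta^2\Big(\sqrt{\Lambda/t}+b_s+\sqrt\Lambda\,\|\nabla_q\psi_s\|_{(1)}\Big).
\]
By \eqref{b} and \eqref{energy}, the last bracket has $L^2[0,t]$-norm $\lesssim\sqrt\Lambda$. The kernel $e^{-\sigma^2\theta^2s/2}$ has $L^1[0,t]$-norm $\lesssim\min\{t,\theta^{-2}\}\le\sqrt t/\theta$. Duhamel's formula and Young's inequality now yield
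\[
\big\|y_s-e^{-\sigma^2\theta^2s/2}\big\|_{L^2[0,t]}\lesssim\sqrt{\Lambda/t}\,\sqrt\Lambda+\sqrt\Lambda\lesssim\sqrt\Lambda .
\]
This proves \eqref{goal}. \qed

\subsection{Lower bounds}

We prove Theorem \ref{thm:rate}(iv). Let $\lambda$ be small, and put $\Lambda=\Lambda(1/\lambda)$, $q=\sqrt\lambda\,e$ and $h=R_\lambda^q1$. We have
\[
u_\lambda=\lambda\int_0^\infty e^{-\lambda t}\mu_t\dd t,\qquad
h-\la h\ra=\int_0^\infty e^{-\lambda t}(\psi_t-c_t)\dd t,\qquad
\|\psi_t-c_t\|\le\|\epsilon_t\| .
\]
If either assertion of (iv) failed, then $\|u_\lambda\|^2$ or $\lambda\Var h$ would be $o(\Lambda)$ as $\lambda\to0$. It is therefore enough to show that
\begin{equation}\label{lower}
\|u_\lambda\|^2\gtrsim\Lambda,\qquad\lambda\Var h\gtrsim\Lambda .
\end{equation}

Let $\varrho(k)=(\lambda+\sigma^2|k|^2/2)^{-1}$. By \eqref{char}, $\|R_\lambda^k1-\varrho(k)\|\lesssim\sqrt{\Lambda/\lambda}$, uniformly in $k$. Hence, for every $g\in\cH$,
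\begin{equation}\label{mean}
\la R_\lambda^kg\ra=\la JR_\lambda^k1,g\ra=\varrho(k)\la g\ra+O\big(\sqrt{\Lambda/\lambda}\,\|g\|\big).
\end{equation}
In particular, $\lambda\la h\ra\to(1+\sigma^2/2)^{-1}$.

\paragraph{Dimensions $3$ and $4$.} We have $\|\nabla_qh\|^2\le2/\lambda$ and $\la\nabla_qh\ra=iq\la h\ra$. So \eqref{two} and \eqref{mean} give
\begin{align*}
\la D_ku_\lambda\ra&=-i(k\cdot e)\,\varrho(k)+O\big(|k|\sqrt{\Lambda/\lambda}\big),\\
\sqrt\lambda\,\la D_kh\ra&=\lambda\la h\ra\,(k\cdot e)\,\varrho(q+k)+O\big(|k|\sqrt{\Lambda/\lambda}\big).
\end{align*}
Take squared $L^2(\nu)$-norms over the ball $|k|\le\lambda^{2/5}$. Since $\wh V(0)>0$, both main terms contribute
\[
\gtrsim\int_{|k|\le\lambda^{2/5}}(\lambda+|k|^2)^{-2}\dd k\gtrsim\Lambda .
\]
The errors contribute $O(\Lambda\lambda^{2d/5-1})=o(\Lambda)$. The first inequality in \eqref{poincare} now gives \eqref{lower}.

\paragraph{Dimensions $d\ge5$.} The first bound in \eqref{lower} is \eqref{ulow}. For the second, let $g=(\lambda-G_q)^*\varphi$. Then $\|g\|\lesssim1$ and $\la g,h\ra=\la\varphi,1\ra=0$, while
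\[
|\la g\ra|=|\la\varphi,G_q1\ra|=\sqrt\lambda\,\|\varphi\|^2 .
\]
Hence $(\Var h)^{1/2}\gtrsim\sqrt\lambda\,|\la h\ra|\gtrsim\lambda^{-1/2}$. \qed

\subsection{Heat kernel bounds and the local limit theorem}

We prove Theorem \ref{thm:local}.

\paragraph{Part (i).} Let $\chi$ and $\chi_y$ be the indicators of the balls $\{|x|\le1\}$ and $\{|x-y|\le2\}$, regarded as elements of $\cK$. By translation invariance, the double integral in (i) equals $\|T_t\chi\|^2$. Moreover,
\[
\bP(|X_t-y|\le1)\lesssim\la\chi,T_t\chi_y\ra\le\|T_{t/2}\chi\|\,\|T_{t/2}\chi_y\| .
\]
Both bounds follow from \eqref{decay}.

\paragraph{Part (ii).} We show that for every $v\in L^1(\mathrm dx\otimes\pi)$ there is $m\in L^1(\pi)$ such that
\begin{equation}\label{llt}
\|T_tv-\bar p_t(x)\,m(\omega)\|_{L^1}\to0 .
\end{equation}
This suffices. Indeed, for $v(x,\omega)=p_1^{\tau_x\omega}(-x)$ the Markov property gives $T_tv(x,\omega)=p_{t+1}^{\tau_x\omega}(-x)$ almost everywhere. The measure preserving substitution $(x,\omega)\mapsto(-x,\tau_x\omega)$ then turns \eqref{llt} into (ii).

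Since $T_t$ is a contraction on $L^1$, the functions $v$ satisfying \eqref{llt} form a closed subspace. So we may assume that $v$ is non-negative, bounded and compactly supported in $x$, with $\|v\|_{(8)}<\infty$. Constants may now depend on $v$. Let $m=\lim m_t$, which exists by Proposition \ref{prop:nash}. Since $\bE|X_t|\lesssim\sqrt t$,
\begin{equation}\label{moment}
\iint|x|\,v_t\dd x\dd\pi\lesssim\sqrt t\qquad(t\ge1).
\end{equation}
Let $\Gamma_t$ denote convolution with $\bar p_t$ in $x$. By \eqref{char} and Plancherel's formula,
\begin{equation}\label{homog}
\|T_tf-\Gamma_tf\|\lesssim\sqrt{\Lambda(t)/t}\;\|f\|\qquad\text{for }f\in L^2(\R^d).
\end{equation}

Fix $\eps\in(0,1/4)$ and put $K=\eps^{-1/2}$. For large $t$, by \eqref{energyK} and \eqref{decay} we can choose $s\in[\eps t,2\eps t]$ with $\|\grad v_s\|^2\lesssim s^{-1-d/2}$. Put $t'=t-s$.

Divide $[-K\sqrt s,K\sqrt s]^d$ into equal cubes $Q$ of side $\delta\sqrt s$. Let $F_Q(\omega)$ be the average of $v_s(\cdot,\omega)$ over $Q$, and let $\bar v=\sum_Q1_QF_Q$. The Poincar\'e inequality on the cubes, Schwarz's inequality and \eqref{moment} give
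\[
\|v_s-\bar v\|_{L^1}\lesssim\delta K^{d/2}+K^{-1}.
\]
Choose $\delta=\delta(\eps)$ so that this is $\lesssim\sqrt\eps$. The number of cubes then depends only on $\eps$. Note that $|Q|^{1/2}\|F_Q\|_{(r)}\le\|v_s\|_{(r)}$.

By Schwarz's inequality, invariance of $\mathrm dx\otimes\pi$ and Lemma \ref{lem:mass}(b),
\[
\|T_{t'}(1_QF_Q)-F_Q\,T_{t'}1_Q\|_{L^1}\lesssim|Q|^{1/2}\sqrt t\,\|F_Q\|_{(1)}\lesssim\sqrt t\,s^{-7d/32}.
\]
This tends to $0$, because $7d/32>1/2$. On the region $U=\{|x|\le K\sqrt t\}\times\Omega$, \eqref{homog} gives
\[
\|F_Q\,(T_{t'}1_Q-\Gamma_{t'}1_Q)\|_{L^1(U)}\lesssim(K\sqrt t)^{d/2}\,\|v_s\|\sqrt{\Lambda(t)/t}\to0 .
\]
Sum over $Q$, and replace $\bar v$ by $v_s$ using the $L^1$-contractivity of $T_{t'}$ and $\Gamma_{t'}$. We obtain
\[
\limsup_{t\to\infty}\|v_t-\Gamma_{t'}v_s\|_{L^1(U)}\lesssim\sqrt\eps .
\]

Next, $\|\bar p_{t'}(\cdot-x)-\bar p_{t'}\|_{L^1}\lesssim|x|/\sqrt t$, so \eqref{moment} yields
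\[
\|\Gamma_{t'}v_s-\bar p_{t'}m_s\|_{L^1}\lesssim\sqrt\eps .
\]
Also $\|\bar p_{t'}-\bar p_t\|_{L^1}\lesssim\eps$ and $m_s\to m$. Outside $U$, both $v_t$ and $\bar p_tm$ have mass $\lesssim K^{-1}=\sqrt\eps$. The upper limit of the norm in \eqref{llt} is therefore $\lesssim\sqrt\eps$, and $\eps$ was arbitrary. \qed

\end{document}
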